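\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\allowdisplaybreaks[1]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}
\title{\Large\textbf{Additive noise and the singularities of the $N$-body problem}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $N$-body problem in $\R^3$ with pair potentials proportional to $|x|^{-\alpha}$, perturbed by additive white noise which acts on the positions and possibly on the velocities. For $\alpha<2$, which includes the Newtonian and Coulomb forces, noise of any intensity makes the equation complete: for every $N$ and every initial condition there is almost surely neither a collision nor an escape to infinity in finite time. With friction, confinement and non-degenerate noise the process is exponentially ergodic. For $1\le\alpha<2$ the local stochastic flow nevertheless blows up. Almost surely some initial conditions lead to a non-collision singularity, already for three bodies, where Painlev\'e's theorem excludes this in the absence of noise. For $\alpha<1$ no initial condition leads to blow-up, and for $\alpha>2$ the noise does not prevent collapse.
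\end{abstract}

\section{Introduction}

Consider $N\ge2$ bodies with positions $q_i\in\R^3$, velocities $v_i\in\R^3$ and masses $m_i>0$, governed by the stochastic differential equation (SDE)
\begin{equation}\label{eq:sde}
\begin{split}
\dd q_i&=v_i\,\dd t+\sigma\,\dd B_i,\\
\dd v_i&=\big(F_i(q)-\gamma v_i-\kappa q_i\big)\,\dd t+\rho\,\dd W_i,
\end{split}
\end{equation}
where
\[
F_i(q):=-\frac1{m_i}\sum_{j\ne i}c_{ij}K(q_i-q_j),\qquad K(x):=\frac{x}{|x|^{\alpha+2}}.
\]
Here $\alpha>0$, $c_{ij}=c_{ji}\in\R$, $\sigma>0$ and $\rho,\gamma,\kappa\ge0$, and the $B_i,W_i$ are independent standard Brownian motions in $\R^3$. For $\alpha=1$, $c_{ij}=m_im_j$ and $\gamma=\kappa=0$ this is Newton's $N$-body problem with additive noise.

Without noise, solutions can cease to exist in two ways. Attracting bodies can collide, with unbounded velocities, and bodies can reach infinity in finite time. Such non-collision singularities are impossible for $N=3$ \cite{Pai}, but they exist for $N=5$ \cite{Xia} and $N=4$ \cite{Xue}. The initial conditions leading to collisions form a null set \cite{Saa71,FK}. Whether this is true of all singularities is the first of Simon's problems \cite{Sim}. It is so for $N\le4$ \cite{Saa77}; see \cite{Qua} for recent progress on larger $N$.

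It is natural to ask whether noise removes these singularities. For complex polynomial equations in the plane, Herzog and Mattingly \cite{HM15} proved that additive noise prevents explosion and creates an invariant measure. Leimbach and Scheutzow \cite{LS} showed that the same equations still explode from exceptional random initial conditions: they are complete, but not strongly complete. A planar equation for which noise in the angular variable does produce a random attractor was constructed in \cite{LMS}, and \cite{CES} shows that additive noise can also destroy strong completeness. Noise is known to prevent the collapse of point vortices \cite{FGP} and of point charges in one dimension \cite{DFV}, and sufficiently rough paths regularize singular particle systems \cite{CG,HaMa}. Collisions of particles with white noise forcing were studied in \cite{Sko}, and Langevin dynamics with singular \emph{repulsive} forces, where the energy controls the solution, in \cite{HM19,LM}. We know of no earlier result which excludes singularities for an arbitrary number of attracting Newtonian bodies under additive white noise.

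In this paper we answer both the question of \cite{HM15} and that of \cite{LS} for equation \eqref{eq:sde}. For attracting forces and $N\ge3$ the outcome is as follows.
\begin{center}
\begin{tabular}{l|l|l}
 & a fixed initial condition & all initial conditions at once\\ \hline
$0<\alpha<1$ & no singularity & no blow-up\\
$1\le\alpha<2$ & no singularity & non-collision singularities exist\\
$\alpha>2$ & collapse is possible & collapse is possible
\end{tabular}
\end{center}
Both thresholds are sharp, and Newton's force lies exactly on the first. The assumption $\sigma>0$ is essential to our proofs. We do not treat noise on the velocities alone, nor Simon's problem itself, and we leave the case $\alpha=2$ open.

\section{Transformation into relative coordinates}

Most estimates concern one pair of bodies at a time. For $i\ne j$ put $x=q_i-q_j$ and $w=v_i-v_j$. Then $\dd x=w\,\dd t+\dd X$, where $X=\sigma(B_i-B_j)$ is a Brownian motion with semigroup $P_t:=e^{\sigma^2t\Delta}$. The generator $\cL$ of \eqref{eq:sde} acts on functions of $(x,w)$ by
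\begin{equation}\label{eq:gen}
\cL\psi=w\cdot\nabla_x\psi+\sigma^2\Delta_x\psi+(F_i-F_j-\gamma w-\kappa x)\cdot\nabla_w\psi+\rho^2\Delta_w\psi .
\end{equation}
Throughout, $C$ and $c$ are positive constants whose values may change. For $0<\beta<3$ and $g(x):=|x|^{-\beta}$ we have the standard heat kernel bounds
\begin{equation}\label{eq:heat}
P_tg(x)\le C(\sqrt t+|x|)^{-\beta},\qquad |\nabla^kP_tg(x)|\le Ct^{-(\beta+k)/2}\quad(k=1,2).
\end{equation}
The following lemma inverts the first two terms of \eqref{eq:gen}. Using a resolvent to absorb a singular drift is an idea of Zvonkin \cite{Zvo}. What matters here is that the bound (ii) holds uniformly in $x$ and $w$.

\begin{lemma}\label{lem:psi}
Let $2<\beta<3$, $\lambda\ge1$ and $\psi(x,w):=\int_0^\infty e^{-\lambda t}P_tg(x+tw)\,\dd t$. Then $\psi$ is smooth on $\{x\neq0\}$, and with $C$ independent of $\lambda$:
\begin{itemize}
\item[(i)] $w\cdot\nabla_x\psi+\sigma^2\Delta_x\psi=\lambda\psi-g$;
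\item[(ii)] $|\nabla_w\psi|+|\Delta_w\psi|\le C\lambda^{-(3-\beta)/2}$;
\item[(iii)] $\psi(x,w)\le C|x|^{2-\beta}$;
\item[(iv)] $\psi(x,w)\to\infty$ as $x\to0$, locally uniformly in $w$.
\end{itemize}
\end{lemma}

\begin{proof}
Locally uniformly on $\{x\ne0\}$, the point $x+tw$ stays away from the origin for small $t$, and there all derivatives of $P_tg$ are bounded uniformly in $t$. So we may differentiate under the integral. Integration by parts in $t$ gives (i). By \eqref{eq:heat},
\[
|\nabla_w^k\psi|\le C\int_0^\infty e^{-\lambda t}t^{(k-\beta)/2}\,\dd t=C\lambda^{-(k+2-\beta)/2}\qquad(k=1,2),
\]
which gives (ii).

For (iii) we integrate $(\sqrt t+|x+tw|)^{-\beta}$. The times with $|x+tw|\ge|x|/2$ contribute at most $C|x|^{2-\beta}$. All other times exceed $t_0:=|x|/(2|w|)$. Their contribution is at most $Ct_0^{1-\beta/2}$, and also at most
\[
\int_\R(\sqrt{t_0}+|w||s|)^{-\beta}\,\dd s=Ct_0^{(3-\beta)/2}|x|^{-1}.
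\]
Use the first bound if $t_0\ge|x|^2$ and the second otherwise.

Finally, if $|x||w|\le1/2$ and $|x|^2\le t\le2|x|^2$, then $|x+tw|\le2\sqrt t$, so $P_tg(x+tw)\ge ct^{-\beta/2}$. Hence $\psi\ge ce^{-2\lambda|x|^2}|x|^{2-\beta}$, and (iv) follows.
\end{proof}

We write $z=(q,v)$ and let $Az:=(v,-\gamma v-\kappa q)$ be the linear part of the drift. We fix a scalar product on $\R^{6N}$, with norm $\|\cdot\|$, and a number $a$ such that $\langle z,Az\rangle\le a\|z\|^2$. If $\gamma,\kappa>0$, then the eigenvalues of $A$ have negative real part, and we choose the scalar product so that $a<0$.

\section{Defining the problem and main results}

The state space is $\cX:=\{(q,v)\in\R^{6N}\colon q_i\ne q_j\text{ for }i\ne j\}$. The noise is additive and the drift is smooth on $\cX$, so \eqref{eq:sde} can be solved path by path. For every $\omega$ and every $z\in\cX$ there is a unique maximal solution $\phi_t(z)$, $t<\mathfrak e(z)$. These solutions form the local stochastic flow.

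\begin{definition}
The equation is \emph{complete} if $\PP(\mathfrak e(z)=\infty)=1$ for every $z\in\cX$. It is \emph{strongly complete} if almost surely $\mathfrak e(z)=\infty$ for all $z\in\cX$. A solution has a \emph{non-collision singularity} if $\mathfrak e(z)<\infty$ and $|q(t)|\to\infty$ as $t\uparrow\mathfrak e(z)$.
\end{definition}

Our first result holds for all $N$, all masses and all coupling constants.

\begin{theorem}\label{thm:complete}
\emph{Let $\alpha<2$. Then \eqref{eq:sde} is complete. If $\gamma,\kappa,\rho>0$, then there is a unique invariant probability measure $\pi$, and for all $z\in\cX$ and $t\ge0$}
\[
\|\PP(\phi_t(z)\in\cdot)-\pi\|_{\mathrm{TV}}\le C\Big(1+|z|+\sum_{i<j}|q_i-q_j|^{-1}\Big)e^{-ct}.
\]
\end{theorem}

The second result shows that the exceptional null sets cannot be chosen independently of $z$.

\begin{theorem}\label{thm:blowup}
\emph{Let $1\le\alpha<2$, $N\ge3$ and $c_{13}c_{23}\ne0$. Almost surely, for every $T>0$ there is $z\in\cX$ with $\mathfrak e(z)\le T$ whose solution satisfies $|q_1(t)-q_2(t)|\to\infty$ as $t\uparrow\mathfrak e(z)$.}
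\end{theorem}

\begin{remark}
In particular the equation is not strongly complete, and no continuation through collisions can turn $\phi$ into a global flow. For the Newtonian three-body problem these singularities are created by the noise, however small $\sigma$ is.
\end{remark}

For $\alpha<1$ we allow solutions to pass through collisions. A \emph{generalized solution} is a continuous path in $\R^{6N}$ along which $\sum_{i<j}|q_i-q_j|^{-1-\alpha}$ is locally integrable and \eqref{eq:sde} holds in integrated form. We work on two-sided Wiener space with its shift $\vartheta$. Let $\Phi_{s,t}(\omega)M$ be the set of values at time $t$ of all generalized solutions which are in the set $M$ at time $s$.

\begin{theorem}\label{thm:attractor}
\emph{Let $\alpha<1$. The following holds almost surely.}
\begin{itemize}
\item[(a)] \emph{A generalized solution on $[s,\infty)$ exists for every $s\in\R$ and every initial point in $\R^{6N}$. For all bounded $M$ and $s<t$, the set $\bigcup_{u\in[s,t]}\Phi_{s,u}M$ is bounded.}
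\item[(b)] \emph{If $\gamma,\kappa>0$, then there is a non-empty compact random set $\mathcal A$ such that $\Phi_{s,t}(\omega)\mathcal A(\vartheta_s\omega)=\mathcal A(\vartheta_t\omega)$ for all $s\le t$ and, for all bounded $M$,}
\[
\lim_{s\to-\infty}\ \sup_{z\in\Phi_{s,0}(\omega)M}\operatorname{dist}(z,\mathcal A(\omega))=0.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Without noise, a head-on collision produces infinite velocities for every $\alpha>0$. So for $\alpha<1$ the noise removes blow-up for all initial conditions at once, and in case (b) it creates a random attractor in the set-valued version of the sense of \cite{CF}. We do not claim that solutions are unique after a collision. By Theorem \ref{thm:complete}, the solution from a fixed point of $\cX$ almost surely has no collision and is therefore unique.
\end{remark}

Finally, the exponent $2$ in Theorem \ref{thm:complete} cannot be increased.

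\begin{theorem}\label{thm:collapse}
\emph{Let $\alpha>2$ and $c_{12}>0$. Then $\sup_{z\in\cX}\PP(\mathfrak e(z)\le1)=1$.}
\end{theorem}

\section{Heuristic idea}

Suppose that two bodies are at a small distance $r$. The noise separates them in a time of order $r^2$, during which the force changes their velocities by about $r^2\cdot r^{-1-\alpha}=r^{1-\alpha}$. A velocity competes with the noise at this scale only if it is of order $1/r$. So the noise controls close encounters when $\alpha<2$.

The kicks $r^{1-\alpha}$ are summable over dyadic scales exactly when $\alpha<1$. In that case even a perfectly aimed encounter has a bounded effect. The difficulty is to show this for all solutions at once, since an exceptional solution may anticipate the noise.

For $\alpha\ge1$ a well aimed encounter can produce any prescribed exchange of momentum. Momentum is conserved in the encounter, but energy is not. We let a third body shuttle between two others and drive them apart, as in the constructions of \cite{MM,Xia,Xue}. There the energy comes from a shrinking binary, whereas here it comes from the noise. To obtain a given kick we look for a short time interval on which the relative Brownian motion is almost at rest, and place the two bodies at the right offset during that interval. A fixed point argument then joins infinitely many such encounters into one solution, in the spirit of the shadowing of collision chains \cite{BM}.

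\section{Auxiliary results and proofs}

\subsection{Proof of Theorem \ref{thm:complete}}

Fix $\beta$ with $\max(2,1+\alpha)<\beta<3$, and set
\[
V_0:=(1+\|z\|^2)^{1/2},\qquad \Psi:=\sum_{i<j}\psi(q_i-q_j,v_i-v_j),\qquad G:=\sum_{i<j}|q_i-q_j|^{-\beta}.
\]
By Lemma \ref{lem:psi}(iv), the function $V:=V_0+\Psi$ has compact sublevel sets in $\cX$. The first and second derivatives of $V_0$ are bounded, so $\cL V_0\le aV_0+C|F|+C$. Given $\varepsilon>0$, by \eqref{eq:gen} and Lemma \ref{lem:psi}(i),(ii) we can fix $\lambda$ so large that
\[
\cL\Psi\le\lambda\Psi-G+\varepsilon(|F|+V_0).
\]
Now $|F|\le CG^{(1+\alpha)/\beta}$, and $\Psi\le CG^{(\beta-2)/\beta}$ by Lemma \ref{lem:psi}(iii). Both exponents are less than one, so
\begin{equation}\label{eq:lyap}
\cL V\le(a+\varepsilon)V-\tfrac12G+C.
\end{equation}
Hence $\cL V\le CV$. If $\mathfrak e_n$ is the exit time from $\{V<n\}$, It\^o's formula gives $\PP(\mathfrak e_n\le t)\le e^{Ct}V(z)/n$. This proves completeness.

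Let $\gamma,\kappa,\rho>0$ and take $\varepsilon=-a/2$. Then $\cL V\le-cV+C$. The process is a non-explosive elliptic diffusion with smooth coefficients on the connected open set $\cX$. So its time-one transition density is bounded below on compact subsets of $\cX\times\cX$. Under these drift and minorization conditions, Harris' theorem \cite[Theorem 6.1]{MT} gives a unique invariant probability measure and the bound $CV(z)e^{-ct}$. Lemma \ref{lem:psi}(iii) finishes the proof. \qed

\subsection{Close encounters}

In this and the next two subsections $1\le\alpha<2$. Note that $K$ is a diffeomorphism of $\R^3\setminus\{0\}$. In the next lemma, $w^-$ and $w^+$ are the relative velocities before and after an encounter, and $\xi$ is the desired value of $\int K(x)\,\dd t$.

\begin{lemma}\label{lem:encounter}
Let $\Lambda\ge1$ and let $X$ be a Brownian motion with semigroup $P_t$. There are $\theta,C,R_*>0$, depending only on $\alpha,\sigma,\Lambda$, with the following property. Let $R\ge R_*$ and $t_*\in[0,\frac12]$, and let $w^-,w^+,\xi\in\R^3$ have norms in $[R/\Lambda,\Lambda R]$. Then there are $h\in(0,R^{-2}]$ and a closed ball $U\subset\{0<|x|\le1/R\}$ with
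\[
hK(U)\supset\{\zeta\colon|\zeta-\xi|\le\theta R\},
\]
and with probability at least $1-1/R$ there is an interval $S=[s,s+h]\subset[t_*,t_*+R^{-5/4}]$ for which the following holds.

Let $J$ be any interval with $S\subset J\subset[0,1]$ and $y\colon J\to\R^3$ any Lipschitz path such that $x:=X+y$ satisfies $x(s)\in U$ and
\[
|y'-w^-|\le\theta R\ \text{ before }S,\qquad |y'|\le R\log R\ \text{ on }S,\qquad |y'-w^+|\le\theta R\ \text{ after }S.
\]
Then
\begin{itemize}
\item[(i)] $|x(t)|\ge C^{-1}(h+R\operatorname{dist}(t,S))$ for $t\in J$;
\item[(ii)] $h|K(x(t))-K(x(s))|\le\theta R/2$ and $h|K(x(t))|\le CR$ for $t\in S$;
\item[(iii)] $|\int_IK(x(t))\,\dd t|\le CR(\log R)^{-1/4}$ for every interval $I\subset J\setminus S$.
\end{itemize}
\end{lemma}

\begin{proof}
We choose in turn $L\ge1$ large, $\theta$ small, $\delta$ small and $R$ large. Put
\[
\ell:=\begin{cases}\exp(-R^{3/2}),&\alpha=1,\\ (R^{-1}\sqrt{\log R})^{1/(\alpha-1)},&\alpha>1,\end{cases}
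\qquad h:=R\ell^{1+\alpha},\qquad M:=h/\ell^2 .
\]
So $M=R$ if $\alpha=1$, and $M=\sqrt{\log R}$ if $\alpha>1$. Since $\alpha<2$, we have $R\ell M\log R\to0$. In particular $R\ell\to0$, $hR^2\to0$ and $hR\log R=o(\ell)$.

Define $b$ by $hK(b)=\xi$. Since $hK(\ell x)=RK(x)$, we have $|b|\asymp\ell$. For the same reason we can take for $U$ the ball with centre $b$ and radius $C_1\theta\ell\le|b|/4$, where $C_1$ depends only on $\alpha$ and $\Lambda$.

\emph{Step 1: on $S$.} For a deterministic interval $S=[s,s+h]$ let
\[
H_S:=\Big\{\sup_{t\in S}|X_t-X_s|\le\delta\ell\Big\}.
\]
By the small ball estimate, $\mathsf p:=\PP(H_S)\ge c\exp(-CM/\delta^2)$. On $H_S$ we have $|x(t)-x(s)|\le2\delta\ell$ for $t\in S$. If $\delta\le\theta$ is small enough, this gives (ii), and also (i) for $t\in S$.

\emph{Step 2: outside $S$.} Put $s^-:=s$, $s^+:=s+h$ and
\[
Y^\pm_u:=b\pm uw^\pm+X_{s^\pm\pm u}-X_{s^\pm},\qquad u\ge0 .
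\]
On $H_S$, every admissible path satisfies
\begin{equation}\label{eq:xY}
|x(s^\pm\pm u)-Y^\pm_u|\le C_2\theta(\ell+Ru),\qquad C_2:=C_1+2 .
\end{equation}
Let $u_1:=LR^{-2}$ and $u_2:=R^{-3/2}$. For $Y=Y^\pm$ define $Z:=\int_0^{u_1}|Y_u|^{-1-\alpha}\dd u$ if $\alpha>1$, and
\[
Z:=\sup_{u\le u_1}\Big|\int_0^uK(Y_r)\,\dd r\Big|+\int_0^{u_1}(\ell+Ru)^{1/2}|Y_u|^{-5/2}\,\dd u\qquad\text{if }\alpha=1 .
\]
Let $E_S$ be the event that, for both signs,
\begin{align}
|X_{s^\pm\pm u}-X_{s^\pm}|&\le Ru/(4\Lambda)&&\text{for }u_1\le u\le u_2,\label{eq:E1}\\
|Y_u|&\ge2C_2\theta(\ell+Ru)&&\text{for }0\le u\le u_1,\label{eq:E2}\\
Z&\le R(\log R)^{-1/4}.\label{eq:E3}
\end{align}
This event is independent of $H_S$. We claim that $\PP(E_S^c)\le1/8$.

By scaling and the law of large numbers, \eqref{eq:E1} fails with arbitrarily small probability if $L$ is large. Fix such an $L$. By the Cameron--Martin formula, the law of $Y$ on $[0,u_1]$ has a density with respect to that of a driftless Brownian motion started at $b$, and the second moment of this density is at most $\exp(\Lambda^2L/(2\sigma^2))$. It therefore suffices to show that \eqref{eq:E2} and \eqref{eq:E3} fail with arbitrarily small probability when $w^\pm=0$.

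In that case $Y$ hits the ball $\{|x|\le r\}$ with probability at most $r/|b|$. It does so after time $u$ with probability at most $r\,\E|Y_u|^{-1}\le Cr/\sqrt u$. If \eqref{eq:E2} fails, then either $\inf|Y|\le4C_2\theta\ell$, or $|Y|\le8C_2\theta Ru$ somewhere on $[u,2u]$ for some $u=2^{-j}u_1$, $j\ge1$. Summing over $j$ bounds the probability by $C\theta(1+\sqrt L)$, which is small for small $\theta$.

If $\alpha>1$, then \eqref{eq:heat} gives $\E Z\le C\ell^{1-\alpha}=CR/\sqrt{\log R}$. If $\alpha=1$, we use $\Delta(x/|x|)=-2K(x)$. By It\^o's formula, $\int_0^uK(Y)$ is the sum of a bounded process and a martingale whose second moment at time $u_1$ is at most
\[
C\int_0^1\E|Y_u|^{-2}\,\dd u\le C\log(1/\ell)=CR^{3/2}.
\]
By \eqref{eq:heat}, the second term of $Z$ has expectation at most
\[
C\int_0^{u_1}(\ell+Ru)^{1/2}(\ell+\sqrt u)^{-5/2}\,\dd u\le C(1+L^{1/4}).
\]
Doob's inequality now gives $\E Z\le CR^{3/4}$ for large $R$. In both cases \eqref{eq:E3} fails with probability tending to zero, and the claim follows.

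Let $E_*$ be the event that $|X_t-X_{t'}|\le R|t-t'|/(4\Lambda)$ for all $t,t'\in[0,1]$ with $|t-t'|\ge u_2$. It occurs whenever the $\frac25$-H\"older seminorm of $X$ is at most $R^{1/10}/(4\Lambda)$. So $\PP(E_*^c)\le1/(2R)$ for large $R$.

On $H_S\cap E_S\cap E_*$ we have $|Y_u|\ge Ru/(2\Lambda)$ for $u\ge u_1$. Hence, for small $\theta$, the inequality in \eqref{eq:E2} holds for all $u$. Then \eqref{eq:xY} gives $|x-Y|\le|Y|/2$, and (i) follows. By (i), the range $u\ge u_1$ contributes at most $CR^{\alpha-1}$ to the integral in (iii). The range $u\le u_1$ contributes at most $CZ$. For $\alpha>1$ this is immediate, and for $\alpha=1$ it follows from
\[
|K(x)-K(Y)|\le C|x-Y||Y|^{-3}\le C(\ell+Ru)^{1/2}|Y|^{-5/2}.
\]
This proves (iii).

\emph{Step 3: finding $S$.} The interval $[t_*,t_*+R^{-5/4}]$ contains $\lfloor R^{1/4}/3\rfloor$ non-overlapping blocks of length $3u_2$. In the middle third of a block, choose $n:=\lfloor u_2/h\rfloor$ non-overlapping intervals $S$ of length $h$. If $\alpha=1$, then $\log n\ge R^{3/2}$ and $\log(1/\mathsf p)=O(R)$. If $\alpha>1$, then $n\ge\lfloor R^{1/2}\rfloor$ and $\log(1/\mathsf p)=O(\sqrt{\log R})$. So $n\mathsf p\to\infty$.

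The number of these intervals for which $H_S$ occurs is binomial, and it exceeds $n\mathsf p/2$ with probability at least $3/4$. The number for which $H_S\cap E_S^c$ occurs has mean at most $n\mathsf p/8$, so it is less than $n\mathsf p/2$ with probability at least $3/4$. Hence, with probability at least $1/2$, the event $H_S\cap E_S$ occurs for some $S$ in the block. Different blocks are independent. So all blocks fail with probability at most $1/(2R)$ for large $R$.
\end{proof}

\subsection{A polygonal orbit}\label{sec:polygon}

We now construct the orbit $\bar q$ which the singular solution will follow. Body $3$ meets body $o(k)$ at time $t_k$, where $o(k):=1$ for odd $k$ and $o(k):=2$ for even $k$. Write $m:=m_3$, $\mu_k:=m_{o(k)}$, $c_k:=c_{3,o(k)}$ and $e_k:=(-1)^ke$ for a fixed unit vector $e$. For $\lambda\in(0,\frac12]$ and small $\tau>0$ let
\[
\tau_k:=\lambda^k\tau,\qquad t_0:=-\tau/2,\qquad t_{k+1}:=t_k+\tau_k,\qquad t_\infty:=\lim t_k\le\tfrac32\tau .
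\]
Starting from $D_0:=1$ and $p_{-1}:=1/\tau$, define for $k\ge0$
\begin{equation}\label{eq:rec}
R_k:=\frac{D_k}{\tau_k},\qquad p_k:=\Big(1+\frac m{\mu_{k-1}}\Big)p_{k-1}+mR_k,\qquad D_{k+1}:=D_k+\tau_k\Big(\frac{p_k}{\mu_k}+\frac{p_{k-1}}{\mu_{k-1}}\Big).
\end{equation}
On $(t_k,t_{k+1})$ the bodies $o(k)$, $o(k-1)$ and $3$ move freely with momenta $p_ke_k$, $-p_{k-1}e_k$ and $(p_{k-1}-p_k)e_k$. Their centre of mass is the origin. We impose
\[
\bar q_3(t_k)=\bar q_{o(k)}(t_k)=\bar q_{o(k-1)}(t_k)+D_ke_k
\]
for $k=0$, and \eqref{eq:rec} then gives it for all $k$. At time $t_k$ only the bodies $3$ and $o(k)$ change their velocities, and their total momentum is conserved. The bodies $j\ge4$ rest at $\bar q_j:=je'$, where $e'\perp e$ is a unit vector.

By \eqref{eq:rec}, $p_{k-1}\le\mu_{k-1}R_k$ for $k\ge1$, while $p_{-1}=R_0$. Hence
\[
mR_k\le p_k-p_{k-1}\le p_k\le CR_k,\qquad (1+m/\mu_k)D_k\le D_{k+1}\le C_0D_k,
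\]
where the constants depend only on the masses. We fix $\lambda:=1/(2C_0)$. Then $D_k\to\infty$, $R_k\le R_{k+1}\le CR_k$, $R_k\ge1/\tau_k$ and $\tau_kD_k\le2^{-k}\tau$. Put
\[
r_k:=R_k^{-5/4},\qquad \eta_k:=\tau_kD_k+\tau_k^{1/4},\qquad \eta:=\sum_{k\ge0}\eta_k .
\]
Then $r_k/\tau_k\le R_kr_k\le\eta_k$, $\eta_{k+1}\asymp\eta_k$, and $\eta\to0$ as $\tau\to0$.

For $k\ge1$, the velocity of body $3$ relative to $o(k)$ jumps at time $t_k$ from $w_k^-$ to $w_k^+$, and the momentum of $o(k)$ increases by $c_k\xi_k$, where
\[
w_k^-=R_{k-1}e_k,\qquad w_k^+=-\frac{D_{k+1}}{\tau_k}e_k,\qquad \xi_k=\frac{p_k-p_{k-2}}{c_k}e_k .
\]
The norms of these vectors lie in $[R_k/\Lambda,\Lambda R_k]$ for some $\Lambda$ independent of $k$ and $\tau$. The intervals $J_k:=[t_k-\tau_{k-1}/2,\,t_k+\tau_k/2]$, $k\ge1$, cover $[0,t_\infty)$. On $J_k$, every pair other than $\{3,o(k)\}$ is at distance at least $1/2$. From now on we restrict $\bar q$ to $[0,t_\infty)$ and reset $t_0:=0$.

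\subsection{Proof of Theorem \ref{thm:blowup}}

Only the increments of $B$ enter the equation and Lemma \ref{lem:encounter}, so we may replace $B$ by $B-B(t_\infty)$. For each $k\ge1$ apply that lemma to $X^k:=\sigma(B_3-B_{o(k)})$ with the data $R_k,t_k,w_k^\pm,\xi_k$. Since $\sum_{k\ge1}R_k^{-1}\le\tau$, the following has probability tending to one as $\tau\to0$: the lemma provides intervals $S_k=[s_k,s_k+h_k]\subset[t_k,t_k+r_k]$ for all $k\ge1$, and the $\frac13$-H\"older seminorms of $\sigma B$ and $\rho W$ on $[0,t_\infty]$ are at most one.

We fix such an $\omega$ and show that, for small $\tau$, some solution stays within bounded distance of $\bar q$ on $[0,t_\infty)$. This proves the theorem. Below, the constants in $O(\cdot)$ do not depend on $k$, $\tau$, $\omega$ or the candidate defined next, and $o(R_k)$ means $R_k$ times a quantity which tends to zero uniformly as $\tau\to0$.

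\emph{Step 1: candidates.} Put $s_0:=0$ and $S_0:=\emptyset$. The \emph{nodes} of a body $i\le3$ are $s_0$ and the times $s_k$ with $i\in\{3,o(k)\}$. A \emph{leg} of body $i$ is an interval $[s_k,s_j]$ between two consecutive nodes. Its length is of order $\tau_k$, and $j\le k+2$. We write $\bar v$ for the constant velocity of $\bar q_i$ on the corresponding interval $(t_k,t_j)$.

A \emph{candidate} is a pair $(y,\zeta)$, where $y\colon[0,t_\infty)\to\R^{3N}$ is continuous and $C^1$ on each $[s_k,s_{k+1}]$, and $\zeta=(\zeta_k)_{k\ge1}$ is a sequence in $\R^3$, subject to three conditions:
\begin{itemize}
\item[(C1)] $|y_i-\bar q_i|\le1/10$ for all $i$, and $|y_i'|\le1$ for $i\ge4$.
\item[(C2)] On each leg $[s_k,s_j]$ of a body $i\le3$, we have $|y_i'-\bar v|\le\theta R_k/2$ outside $S_k$, and $|y_i'|\le\frac12R_k\log R_k$ on $S_k$.
\item[(C3)] The path $x_k:=X^k+y_3-y_{o(k)}$ satisfies $x_k(s_k)\in U_k$, and $|\zeta_k-\xi_k|\le\theta R_k$, for all $k\ge1$.
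\end{itemize}
The candidates form a closed convex subset of a Fr\'echet space, with $C^1$ convergence on each $[s_k,s_{k+1}]$ and convergence of each $\zeta_k$. For every candidate, Lemma \ref{lem:encounter} applies to $x_k$ on $J_k$. Put $q:=y+\sigma B$ and
\[
I_i(t):=\int_0^t\big(F_i(q)-\gamma y_i'-\kappa q_i\big)\,\dd s+\rho W_i(t).
\]
Then $(q,y')$ solves \eqref{eq:sde} exactly when all the functions $y_i'-I_i$ are constant.

For $i\ge4$ the forces are bounded, so $|I_i|\le1$ for small $\tau$. Let $i\le3$. On $J_k$ only the force between $3$ and $o(k)$ can be large. Moreover $|q|=O(D_k)$ there, and $\int_{J_k}|y'|=O(D_k)$. So for $t,t'\in J_k$,
\begin{equation}\label{eq:I}
m_i\big(I_i(t')-I_i(t)\big)=\big(\mathbf 1_{i=o(k)}-\mathbf 1_{i=3}\big)\,c_k\int_t^{t'}K(x_k)\,\dd s+O(D_k).
\end{equation}
By Lemma \ref{lem:encounter}(i), the integral of $|K(x_k)|$ over the part of $J_k$ outside the window $(t_k-2r_k,t_k+2r_k)$ is $O(R_k^{\alpha/4-1})=O(1)$.

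Consider a leg $[s_k,s_j]$ of body $i$. By \eqref{eq:I} and Lemma \ref{lem:encounter}, the oscillation of $I_i$ on the leg is $O(R_k)$. It is $o(R_k)$ if we remove $S_k$, and $O(D_k)$ if we remove the windows around $t_k$ and $t_j$. Let $\bar I$ be the mean of $I_i$ over the leg. Since $\tau_kD_k+r_kR_k=O(\eta_k)$, we obtain
\begin{equation}\label{eq:mean}
\int_{s_k}^{s_j}|I_i-\bar I|\,\dd t=O(\eta_k),\qquad
I_i(t)-\bar I=\begin{cases}O(\eta_k/\tau_k)&\text{outside these two windows},\\ o(R_k)&\text{outside }S_k,\\ O(R_k)&\text{on }S_k .\end{cases}
\end{equation}

\emph{Step 2: a new path.} Given a candidate, we define $\hat y$ with $\hat y(0):=\bar q(0)$. For $i\ge4$ let $\hat y_i':=I_i$. For $i\le3$ we prescribe the values at the nodes,
\begin{equation}\label{eq:nodes}
\hat y_{o(k)}(s_k):=\bar q_3(t_k)+\delta_k,\qquad \hat y_3(s_k):=\hat y_{o(k)}(s_k)+K^{-1}(\zeta_k/h_k)-X^k(s_k),
\end{equation}
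and require $\hat y_i'-I_i$ to be constant on each leg. The vectors $\delta_k$, $k\ge1$, are still to be chosen, and $\delta_0:=0$. We have $K^{-1}(\zeta_k/h_k)\in U_k$, so the last two terms in \eqref{eq:nodes} are $O(\eta_k)$. Therefore, on a leg $[s_k,s_j]$,
\begin{equation}\label{eq:slope}
\hat y_i'=\bar v+\frac{\delta_j-\delta_k}{s_j-s_k}+I_i-\bar I+O(\eta_k/\tau_k),
\end{equation}
where the error term is constant on the leg and independent of $\delta$. Replacing $I$ by $0$ and taking $\delta=0$ and $\zeta=\xi$ in this construction gives a candidate, so the set of candidates is not empty.

Let $\Delta_{k,i}$ be the jump of $\hat y_i'-I_i$ at $s_k$. We choose $\delta$ so that these artificial jumps conserve momentum:
\begin{equation}\label{eq:balance}
m\Delta_{k,3}+\mu_k\Delta_{k,o(k)}=0\qquad(k\ge1).
\end{equation}
The velocities $\bar v$ conserve momentum. By \eqref{eq:mean}, the means $\bar I$ on the legs before and after $s_k$ equal $I_i(t_k-2r_k)$ and $I_i(t_k+2r_k)$ up to $O(\eta_k/\tau_k)$. By \eqref{eq:I}, the function $mI_3+\mu_kI_{o(k)}$ changes by only $O(D_k)$ between these two times. So \eqref{eq:slope} turns \eqref{eq:balance} into
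\begin{equation}\label{eq:network}
\sum\frac{m_i}{|s_j-s_k|}(\delta_j-\delta_k)=f_k,\qquad f_k=O(\eta_k/\tau_k).
\end{equation}
The sum runs over the four legs with endpoint $s_k$, where $i$ is the body and $s_j$ the other endpoint. The vector $f_k$ is independent of $\delta$ and continuous in the candidate.

This is Poisson's equation on an electrical network with vertices $0,1,2,\dots$ and one edge of conductance $m_i/|s_j-s_k|$ for each leg. Let $\mathcal G_n$ be its Green function with zero values at $0$ and at all vertices beyond $n$. By the maximum principle, $0\le\mathcal G_n(k,j)\le\mathcal G_n(j,j)$. The latter is the effective resistance from $j$ to the boundary, which by Rayleigh's principle is at most the resistance of any one path \cite[Chapter 2]{LP}. The legs of body $3$ give
\[
\mathcal G_n(k,j)\le(t_\infty-s_j)/m\le C\tau_j .
\]
As $n\to\infty$, $\mathcal G_n$ increases to a limit $\mathcal G$. We set $\delta_k:=-\sum_j\mathcal G(k,j)f_j$. This solves \eqref{eq:network}, is continuous in the candidate by dominated convergence, and satisfies $\delta_k=O(\eta)$.

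From \eqref{eq:mean}, \eqref{eq:slope} and $1/\tau_k\le R_k$ we get $\hat y_i-\bar q_i=O(\eta)$. On each leg we also get
\begin{equation}\label{eq:newv}
\hat y_i'=\bar v+o(R_k)\ \text{ outside }S_k,\qquad \hat y_i'=O(R_k)\ \text{ on }S_k .
\end{equation}
So $\hat y$ satisfies (C1) and (C2) for small $\tau$. By \eqref{eq:nodes} it satisfies the first part of (C3).

\emph{Step 3: the fixed point.} Define
\[
\hat\zeta_k:=h_kK(x_k(s_k))+\mu_k\Delta_{k,o(k)}/c_k .
\]
Evaluate $\hat y_{o(k)}'-I_{o(k)}$ just before $s_k$ and just after $s_k+h_k$. By \eqref{eq:newv} and \eqref{eq:I},
\[
\mu_k\Delta_{k,o(k)}=c_k\xi_k-c_k\int_{S_k}K(x_k)\,\dd t+o(R_k).
\]
Lemma \ref{lem:encounter}(ii) now gives $|\hat\zeta_k-\xi_k|\le\theta R_k/2+o(R_k)\le\theta R_k$. So $(y,\zeta)\mapsto(\hat y,\hat\zeta)$ maps candidates to candidates.

On each $[s_k,s_{k+1}]$ the distances between the bodies are bounded below, uniformly over the candidates, by (C1) and Lemma \ref{lem:encounter}(i). Hence the map is continuous, and the functions $\hat y'$ are bounded and equicontinuous on each such interval. The image is therefore relatively compact, and the Schauder--Tychonoff theorem gives a fixed point $(y,\zeta)$.

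Since $y=\hat y$, equation \eqref{eq:nodes} gives $h_kK(x_k(s_k))=\zeta_k$. Since $\zeta=\hat\zeta$, it follows that $\Delta_{k,o(k)}=0$, and then $\Delta_{k,3}=0$ by \eqref{eq:balance}. Thus all $y_i'-I_i$ are constant, and $(y+\sigma B,y')$ is a collision-free solution on $[0,t_\infty)$. By (C1) we have $|q_1-q_2|\ge D_k-1$ on $[t_k,t_\infty)$, and $D_k\to\infty$. \qed

\subsection{Bounds along all Lipschitz curves}

Theorem \ref{thm:attractor} rests on an estimate which allows the curve to depend on the whole Brownian path. Related averaging estimates appear in \cite{Dav,CG}, and a supremum over curves was studied in dimension one in \cite{BB}.

\begin{lemma}\label{lem:curves}
Let $X$ be a Brownian motion in $\R^3$ and $0<p<2$. There is a random variable $\Theta$ with finite moments of all orders such that
\[
\int_0^1|X_t+y_t|^{-p}\,\dd t\le\Theta
\]
for all paths $y$ for which $t\mapsto y_t-tw$ is $1$-Lipschitz for some $w\in\R^3$.
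\end{lemma}

\begin{proof}
Let $\epsilon_n:=2^{-n/2}$. Let $\nu_n(y)$ be the number of dyadic intervals of length $2^{-n}$ in $[0,1]$ which contain a time with $|X_t+y_t|\le\epsilon_n$. Let $\bar\nu_n$ be the maximum of the same number over affine paths $y$, with $2\epsilon_n$ in place of $\epsilon_n$. On an interval of length $2^{-\lceil n/2\rceil}\le\epsilon_n$, an admissible path is within $\epsilon_n$ of an affine one. Hence
\begin{equation}\label{eq:nu}
\nu_n(y)\le\bar\nu_n\,\nu_{\lceil n/2\rceil}(y).
\end{equation}

We claim that $\PP(\bar\nu_n>n^6)\le Ce^{-cn^2}$. By a union bound over dyadic points, outside an event of probability $Ce^{-cn^2}$ we have
\[
|X_t-X_s|\le n(|t-s|\vee2^{-n})^{1/2}\qquad\text{for all }s,t\in[0,1].
\]
Assume this, and let $y_t=y_0+tw$.

Suppose $|w|\ge1/\epsilon_n$. If $|X+y|\le2\epsilon_n$ at two times $s<t$, then $u:=2^n(t-s)$ satisfies $u\le4+n(u\vee1)^{1/2}$. So at most $Cn^2$ intervals are counted.

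Suppose $|w|<1/\epsilon_n$. No interval is counted unless $|y_0|\le n+2+1/\epsilon_n$. We may thus replace $(y_0,w)$ by a point of a deterministic $\epsilon_n$-net with at most $C^n$ elements. The left endpoint $t$ of every counted interval then satisfies $|X_t+y_0+tw|\le(n+5)\epsilon_n$. Fix a point of the net. Given the past at any dyadic time, the expected number of remaining endpoints with this property is at most $1+Cn^3\sum_{i\ge1}i^{-3/2}\le Cn^3$. By Markov's inequality and the strong Markov property, their total number exceeds $Ckn^3$ with probability at most $2^{-k}$. Taking $k$ of order $n^3$ and summing over the net proves the claim.

Let $n_0\ge2$ be minimal such that $\bar\nu_n\le n^6$ for all $n\ge n_0$. By the claim, $2^{n_0}$ has all moments. Iterating \eqref{eq:nu} gives $\nu_n(y)\le2^{n_0}n^{6(1+\log_2n)}$. In particular $X+y$ vanishes only on a null set of times, and since $p<2$,
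\[
\int_0^1|X_t+y_t|^{-p}\,\dd t\le C+C\sum_{n\ge1}2^{np/2}2^{-n}\nu_n(y)\le C2^{n_0}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:apriori}
Let $1+\alpha<p<2$. There is an integrable random variable $\Xi$, depending on the increments of the noise in $[0,1]$, such that every generalized solution on an interval $[s,t]\subset[0,1]$ satisfies
\[
\sup_{[s,t]}\|z\|\le C\|z(s)\|+\Xi,\qquad \int_s^t\sum_{i<j}|q_i-q_j|^{-p}\,\dd u\le\Xi\,(1+\|z(s)\|).
\]
If $\gamma,\kappa>0$ and $[s,t]=[0,1]$, then also $\|z(1)\|\le e^{a/2}\|z(0)\|+\Xi$. The same bounds hold if $K$ is replaced by any function whose norm is at most $|K|$.
\end{lemma}

\begin{proof}
Let $\Theta\ge1$ bound the sum over all pairs of the variables from Lemma \ref{lem:curves}. If $|v(u)-v(u_0)|\le1/2$ on an interval starting at $u_0$, then each $q_i-q_j$ has the form considered in that lemma. So the integral of $\sum|q_i-q_j|^{-p}$ over the interval is at most $\Theta$. If the length is at most $h$, H\"older's inequality bounds the integral of $|F|$ by $C\Theta h^{1-(1+\alpha)/p}$.

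Given $\varepsilon\in(0,\frac18]$, choose a random $h\le1$ such that this bound is at most $\varepsilon$ and $\rho W$ oscillates by at most $1/4$ on intervals of length $h$. We can do so with $1/h$ having all moments.

Cut $[s,u]$ into consecutive intervals, ending each as soon as its length reaches $h$ or $v$ has moved by $1/2$. In the second case the linear drift must account for a change of at least $1/8$, so the integral of $\|z\|$ over the interval is at least $c$. The number of intervals is therefore at most
\[
n:=1+\frac1h+C\int_s^u\|z\|\,\dd r,
\]
with $C$ independent of $\varepsilon$. Consequently $\int_s^u|F|\le\varepsilon n$ and $\int_s^u\sum|q_i-q_j|^{-p}\le\Theta n$. By variation of constants,
\[
\|z(u)\|\le e^{a(u-s)}\|z(s)\|+C\varepsilon\int_s^u\|z\|\,\dd r+\Xi',
\]
where $\Xi'$ has all moments. Gronwall's lemma gives the first bound, and the second follows. For the last one, insert the first bound into the integral and take $\varepsilon$ small.
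\end{proof}

\subsection{Proof of Theorem \ref{thm:attractor}}

Apply Lemma \ref{lem:apriori} on each interval $[n,n+1]$, with $\Xi_n:=\Xi\circ\vartheta_n$. This gives the boundedness in (a).

Consider a sequence of generalized solutions on a compact time interval with bounded initial values. The forces are bounded in $L^{p/(1+\alpha)}$, so they are uniformly integrable and the solutions are equicontinuous. Along any uniformly convergent subsequence, Fatou's lemma shows that $\sum|q_i-q_j|^{-p}$ is integrable for the limit. Hence the forces converge almost everywhere, and in $L^1$ by Vitali's theorem. So the limit is a generalized solution. The same argument applies to the global solutions for the Lipschitz kernels $x/(k^{-1}+|x|^2)^{1+\alpha/2}$ as $k\to\infty$. This proves existence, and hence (a).

For (b), let $\mathcal E(\omega)$ be the set of generalized solutions on $\R$ with $\|z(t)\|=O(|t|)$ as $t\to-\infty$. Put $\mathcal A(\omega):=\{z(0)\colon z\in\mathcal E(\omega)\}$, so that $\mathcal A(\vartheta_t\omega)=\{z(t)\colon z\in\mathcal E(\omega)\}$. Generalized solutions can be concatenated and continued, which gives the invariance. The set $\mathcal A$ is measurable for the completed $\sigma$-field by the projection theorem.

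Since $\Xi$ is integrable, almost surely $\Xi_n=o(|n|)$ as $n\to-\infty$. The same is then true of
\[
b_n:=\sum_{j\ge1}e^{a(j-1)/2}\,\Xi_{n-j}.
\]
By Lemma \ref{lem:apriori}, a generalized solution on $\R$ belongs to $\mathcal E$ if and only if $\|z(n)\|\le b_n$ for all $n\in\mathbb Z$. The compactness argument above shows that $\mathcal A$ is compact.

Let $z^k$ be generalized solutions which start in a bounded set at times $s_k\to-\infty$. Lemma \ref{lem:apriori} gives $\limsup_k\|z^k(n)\|\le b_n$ for every $n$. So a subsequence converges locally uniformly to an element of $\mathcal E$. This shows that $\mathcal A$ is non-empty and attracts bounded sets. \qed

\subsection{Proof of Theorem \ref{thm:collapse}}

Let $\mu:=c_{12}(m_1^{-1}+m_2^{-1})$. The two-body flow $x'=w$, $w'=-\mu K(x)$ conserves $E:=|w|^2/2-\mu/(\alpha|x|^\alpha)$ and $x\times w$. Put
\[
Q:=|x|^\alpha|E|+|x|^{\alpha/2-1}|x\times w|,\qquad \mathcal U_r:=\{|x|=r,\ x\cdot w<0,\ Q\le\delta\}.
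\]
While $Q\le\delta$, the squared radial velocity is $|x|^{-\alpha}(2\mu/\alpha+O(\delta))$. Fix $\delta$ small. Since $\alpha>2$, the quantity $Q$ decreases with $|x|$. So every orbit from the compact set $\mathcal U_1$ crosses $|x|=1/2$ transversally, within a bounded time, with $Q\le2^{1-\alpha/2}\delta<\delta$.

By continuous dependence there are $T,\varepsilon>0$ with the following property. If continuous perturbations of supremum norm at most $\varepsilon$ are added to the two integral equations, then every solution from $\mathcal U_1$ still reaches $\mathcal U_{1/2}$ by time $T$, and stays in a fixed compact subset of $\{x\ne0\}$ until then.

The scaling $(x,w,t)\mapsto(x/r,\,r^{\alpha/2}w,\,t/r^{1+\alpha/2})$ preserves the two-body flow and maps $\mathcal U_r$ to $\mathcal U_1$. Choose $\chi<1/2$ with $\chi(1+\alpha/2)>1$, and suppose that the $\chi$-H\"older seminorms of $B$ and $W$ on $[0,1]$ are at most $H$.

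Start \eqref{eq:sde} with $(q_1-q_2,v_1-v_2)\in\mathcal U_{r_0}$. Place the centre of mass of this pair and the other bodies at rest at fixed, well separated points. As long as $|q_1-q_2|$ is small, this centre of mass and the other bodies feel bounded interaction forces. So they stay separated for a time depending on $H$ but not on $r_0$.

During a passage from $\mathcal U_r$ to $\mathcal U_{r/2}$, the rescaled perturbation of the equation for $x$ is at most $CHr^{\chi(1+\alpha/2)-1}$. That of the equation for $w$ is at most $C(1+H)r^{\alpha/2}$. If $r_0$ is small, both are below $\varepsilon$ for all $r\le r_0$. The pair then passes through all the sets $\mathcal U_{2^{-n}r_0}$ within total time $Cr_0^{1+\alpha/2}$, so $\mathfrak e(z)\le1$. Letting $H\to\infty$ proves the theorem. \qed

\begin{remark}
The proof of Theorem \ref{thm:complete} uses neither the conservation laws nor the form of the force. It applies to any smooth $F$ on the collision-free configurations with $|F(q)|\le C(1+\sum_{i<j}|q_i-q_j|^{-1-\alpha})$ for some $\alpha<2$, and to bodies moving in $\R^d$ for any $d\ge3$.
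\end{remark}

\end{document}
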